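# The optimal arithmetic condition for linearizing two commuting holomorphic germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rationally independent rotation numbers for which every pair of commuting holomorphic germs of $(\mathbb C,0)$ is linearizable. The answer is not the simultaneous Brjuno condition, but the much weaker condition obtained by replacing $\log$ with $\log\log$. The same condition is optimal for pairs of commuting analytic circle diffeomorphisms close to rotations. It is sufficient for any number $k\ge2$ of commuting maps.

## 1. Introduction

Let $\alpha=(\alpha_1,\dots,\alpha_k)\in\mathbb R^k$, with $1,\alpha_1,\dots,\alpha_k$ linearly independent over $\mathbb Q$. Put
$$\omega(m)=\min_{1\le q\le m}\ \max_j\ \operatorname{dist}(q\alpha_j,\mathbb Z),\qquad \ell(x)=\log\log\frac{16}{x},$$
$$\mathcal B(\alpha)=\sum_{s\ge0}2^{-s}\log\frac1{\omega(2^s)},\qquad \mathcal P(\alpha)=\sum_{s\ge0}2^{-s}\,\ell(\omega(2^s)).$$
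For $k=1$, let $q_n$ be the continued fraction denominators. Then $\mathcal B<\infty$ is Brjuno's condition $\sum q_n^{-1}\log q_{n+1}<\infty$, and $\mathcal P<\infty$ is Pérez-Marco's condition $\sum q_n^{-1}\log\log q_{n+1}<\infty$.

### Previous results

For one germ, or one analytic circle diffeomorphism close to a rotation, Brjuno's condition is optimal for linearization (Brjuno [Br], Yoccoz [Y1, Y2]). Pérez-Marco's condition is optimal for one germ without small periodic orbits [P1].

For $k\ge2$ commuting maps, the following was known.

- Moser [M] proved local linearization under a simultaneous Diophantine condition.
- Pérez-Marco [P2] showed that some arithmetic condition is needed, by constructing non-linearizable germs with uncountable centralizer.
- The best sufficient conditions for germs were of Brjuno type: DeLatte [D], Biswas [Bi], Raissy [R]. Biswas also obtained a $\log\log$ condition under the extra hypothesis that there are no periodic orbits.
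- Fayad and Khanin [FK] proved the global theorem on the circle for Diophantine vectors. They raised the problem of finding the optimal arithmetic condition in the analytic category. See [Pe] for recent results in finite smoothness.

### New results

**Theorem A (germs).** Let $k\ge2$.

1. If $\mathcal P(\alpha)<\infty$, then any commuting holomorphic germs $f_j(z)=e^{2\pi i\alpha_j}z+O(z^2)$, $1\le j\le k$, are simultaneously linearizable.
2. If $k=2$ and $\mathcal P(\alpha)=\infty$, then there are such commuting germs that are not linearizable.

Call analytic circle diffeomorphisms with rotation numbers $\alpha_j$ *$(h,\epsilon)$-close to rotations* if they have lifts $F_j$ that are holomorphic on $|\operatorname{Im}z|<h$ and satisfy $|F_j(z)-z-\alpha_j|\le\epsilon$ there.

**Theorem B (circle maps).** Let $k\ge2$.

1. If $\mathcal P(\alpha)<\infty$, then for every $h>0$ there is $\epsilon>0$ such that commuting diffeomorphisms that are $(h,\epsilon)$-close to rotations are simultaneously analytically linearizable. If $h\ge C\mathcal P(\alpha)$, where $C$ is an absolute constant, one can take $\epsilon=1$.
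2. If $k=2$ and $\mathcal P(\alpha)=\infty$, then for all $h,\epsilon>0$ there is a commuting pair that is $(h,\epsilon)$-close to rotations and is not analytically linearizable.

**Corollary C.** For an irrational number $\alpha$, the following are equivalent.

- $\sum q_n^{-1}\log\log q_{n+1}=\infty$.
- Some non-linearizable germ with rotation number $\alpha$ commutes with a germ whose rotation number is not in $\mathbb Q+\mathbb Q\alpha$.

If the series converges, every non-linearizable germ with rotation number $\alpha$ has countable centralizer.

Theorem A(1) covers some vectors with $\liminf\omega(m)^{1/m}=0$. For these there is no uniform lower bound on the size of the Siegel disk (§7). We do not treat the converse for $k\ge3$, or circle maps far from rotations.

### Method

Goncharuk and Yampolsky [GY] renormalize conformal maps of an annulus that need not preserve any curve. They uniformize a fundamental strip by a Beltrami equation, and use the fact that nonlinearity is contracted on the resulting tall cylinder.

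We use a version of their chart far from the fixed point or invariant circle. If $F$ is close to the identity, each trajectory of the vector field $i(F-\mathrm{id})$ carries a fundamental strip of $F$. A commuting map $G$ acts on the quotient cylinder.

If a trajectory issuing from the fixed point or circle is complete, this cylinder is infinite. Then $G$ is a translation by Liouville's theorem, and the whole group is linearizable. Otherwise $F-\mathrm{id}$ satisfies a minimum modulus bound. This reduces the loss of height in a renormalization step with rotation number $\delta$ from $\log(1/\delta)$ to $\log\log(1/\delta)$.

We iterate as in Biswas's version [Bi] of Yoccoz's scheme. The counterexamples come from running renormalization backwards, an idea due to Yoccoz [Y1] and developed by Pérez-Marco [P1, P2].

## 2. Conventions

We treat the germ case and the circle case together. Germs are lifted by $z\mapsto e^{2\pi iz}$. The letter $C$ denotes absolute constants. Assume $|\alpha_j|<1/2$, and put $\Gamma=\mathbb Z+\sum\mathbb Z\alpha_j$. Write $T_\gamma(z)=z+\gamma$ and $T=T_1$. Let
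$$\Pi_h=\{\operatorname{Im}z>-h\}\ \text{ (germ case)},\qquad \Pi_h=\{|\operatorname{Im}z|<h\}\ \text{ (circle case)},$$
and $Q(R,h)=\{z\in\Pi_h:|\operatorname{Re}z|<R\}$. The *base* is $i\infty$ in the germ case and $\mathbb R$ in the circle case.

We define a group $\mathcal G$ of maps near the base.

- **Germ case.** An element is a germ of holomorphic map, defined high enough in every vertical strip, such that $\Psi(z)=az+b+o(1)$ as $\operatorname{Im}z\to+\infty$ in each strip, with $a>0$. It has *translation number* $\gamma\in\mathbb R$ if $\Psi(z)=z+\gamma+o(1)$.
- **Circle case.** An element is a real-analytic diffeomorphism of $\mathbb R$ with $\Psi(x)/x\to a>0$ as $|x|\to\infty$. It has translation number $\gamma$ if $\Psi^n(x)/n\to\gamma$ as $|n|\to\infty$, for all $x$.

We call $a$ the *slope*. Conjugation by $\Psi$ multiplies translation numbers by $a$.

An *action* is a homomorphism $\gamma\mapsto F_\gamma$ from $\Gamma$ to $\mathcal G$ such that $F_\gamma$ has translation number $\gamma$. It is *linearizable* if it is conjugate in $\mathcal G$ to a group of translations. Lifts of commuting germs or circle maps define an action with $F_1=T$. This action is linearizable exactly when the original maps are simultaneously linearizable.

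**Lemma 1.** An action is linearizable as soon as two maps $F_a,F_b$ with $a/b$ irrational are simultaneously conjugate in $\mathcal G$ to translations.

*Proof.* After conjugating, each $F_\gamma-\mathrm{id}$ has two real periods with irrational ratio. So it is constant. ∎

Suppose $F\in\mathcal G$ commutes with $T$, has translation number $\gamma$, and extends holomorphically to $\Pi_h$ with $|F-T_\gamma|\le M$. The periodic function $F-T_\gamma$ vanishes at $i\infty$ or at a real point. Its Fourier series therefore gives
$$|F-T_\gamma|+|F'-1|\le CMe^{-2\pi d}\tag{1}$$
at points of $\Pi_h$ at distance $d\ge1$ from $\partial\Pi_h$. If $M\le1$, we say that $F$ has *height* $h$. By (1), the inverse of such a map, and a composition of two such maps, have height $h-C$.

## 3. A welding lemma

The following is a weighted version, with several cuts, of the chart construction in [GY, §2].

**Lemma 2.** There is an absolute $\rho_0>0$ with the following property. Let $(\Omega,\Omega')$ be $(\Pi_h,\Pi_{h-1})$ or $(\mathbb C,\mathbb C)$. Let $m\ge1$ be an integer, and let $\rho:\mathbb R\to(0,\rho_0/m]$ be such that $\log\rho$ is $(1/m)$-Lipschitz. For $j\in\mathbb Z$, let $\tau_j$ be holomorphic on $\{z\in\Omega:|\operatorname{Re}z-j|<1/4\}$, with
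$$|\tau_j(z)-z|\le\rho(\operatorname{Im}z),\qquad \tau_{j+m}=T_m\tau_jT_{-m}.$$
Then there are holomorphic maps $\psi_j$ on $V_j=\{z\in\Omega':j-\frac18<\operatorname{Re}z<j+\frac98\}$ such that
$$\psi_j=\psi_{j-1}\tau_j\ \text{ near }\operatorname{Re}z=j,\qquad \psi_{j+m}=T_m\psi_jT_{-m},$$
$$|\psi_j'(z)-1|\le Cm\rho(\operatorname{Im}z),\qquad |\psi_j-\mathrm{id}|\le C\int_{\mathbb R}\rho.$$
The $\psi_j$ are real-symmetric if the $\tau_j$ are. If $\Omega=\mathbb C$, they identify the surface obtained by gluing the strips with $\mathbb C$.

*Proof.* Fix a smooth function $\vartheta$ equal to $1$ on $(-\infty,0.2]$ and to $0$ on $[0.22,\infty)$. On a slight enlargement of $V_j$, with $j-\frac16<\operatorname{Re}z<j+\frac76$, put
$$s_j(z)=z+\vartheta(\operatorname{Re}z-j)\,(\tau_j(z)-z).$$
This map is $C\rho$-close to the identity in $C^1$, and $s_j=s_{j-1}\tau_j$ near $\operatorname{Re}z=j$.

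Let $\mu$ be the Beltrami coefficient of $s_j^{-1}$ on the image of $\{0.2\le\operatorname{Re}z-j\le0.22\}$, and zero elsewhere. It is $m$-periodic, and $|\mu|\le C\rho$. Let $\chi$ be the quasiconformal homeomorphism of $\mathbb C$ with coefficient $\mu$ that fixes $0$ and $m$. It commutes with $T_m$. The maps $\psi_j=\chi s_j$ are holomorphic and have all the stated properties, except possibly the two estimates.

We claim that $f=\chi-\mathrm{id}$ oscillates by at most $Cm\rho(y)$ on any square of side $m$ at height $y$. The first estimate then follows from Cauchy's inequality. The second follows by summing over a column of squares, since $f(0)=0$.

To prove the claim, rescale so that $m=1$. The map $\chi$ is $2$-quasiconformal and commutes with $T$. By quasisymmetry, images of unit squares have bounded diameter. By Bojarski's higher integrability theorem, $\chi_z$ is then uniformly bounded in $L^p$ on unit squares, for an absolute $p>2$. See [AIM] for these facts. We have
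$$f(z)-f(z')=\iint_{\mathbb C/\mathbb Z}\mu(\zeta)\chi_\zeta(\zeta)\,\big[\cot\pi(z-\zeta)-\cot\pi(z'-\zeta)\big]\,dA(\zeta),$$
because the difference of the two sides is entire and periodic in $z$, grows at most linearly, and vanishes at $z'$. For $|z-z'|\le2$, the kernel is locally bounded in $L^{p/(p-1)}$ and decays like $e^{-2\pi|\operatorname{Im}(z-\zeta)|}$. Hölder's inequality on unit squares gives
$$|f(z)-f(z')|\le C\sum_{n\in\mathbb Z}e^{-2\pi|n|}\rho(\operatorname{Im}z+n)\le C\rho(\operatorname{Im}z).\qquad∎$$

Taking $m=1$ and $\tau_j=T_{j-1}FT_{-j}$ gives the following.

**Corollary 3.** Let $F$ be holomorphic on $\{z\in\Omega:|\operatorname{Re}z|<1\}$ with $|F(z)-z-1|\le\rho(\operatorname{Im}z)$. Then there is a holomorphic map $\Psi$ on $V_0$ with $\Psi F=T\Psi$ and $|\Psi'-1|\le C\rho$. If $\Omega=\mathbb C$, it identifies $V_0/F$ with $\mathbb C/\mathbb Z$.

If $\Omega$ is unbounded above and $\rho$ is integrable at $+\infty$, then $\Psi-\mathrm{id}$ has a limit at $i\infty$. We always extend $\Psi$ by its functional equation.

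## 4. The main estimate

**Proposition 4.** There is an absolute constant $K$ with the following property. Let $F,G$ be commuting maps of height $h$ with translation numbers $\delta\in(0,1/2]$ and $\theta\delta$, where $\theta\in(-1,1)$ is irrational. Suppose that $h\ge13\ell(\delta)+1$ and that $F,G$ are not simultaneously conjugate to translations. Then
$$|F-\mathrm{id}|\le K\delta\quad\text{on }\Pi_{h-13\ell(\delta)}.$$

*Proof.* We may assume that $\delta$ is small. Replace $G$ by $GF^2$, so that $1<\theta<3$ and $G$ has height $h-C$. Put
$$L=\log(1/\delta),\qquad h_j=h-3j\log L,\qquad v=F-\mathrm{id},\qquad w=G-\mathrm{id}.$$
By (1), the functions $v,v',w,w'$ are bounded by $L^{-2}$ on $\Pi_{h_1}$. On $\Pi_{h_1-1}$, commutation reads
$$v(z+w(z))-v(z)=w(z+v(z))-w(z).\tag{2}$$

**Step 1: $|w|\le4|v|$ on $\Pi_{h_2}$.**

The function $v$ takes the value $\delta$ at $i\infty$ or at a real point. By the maximum principle, and symmetry in the circle case, every horizontal line in $\Pi_{h_1}$ contains a point where $|v|\ge\delta$.

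Let $z\in\Pi_{h_1-10}$, and choose such a point $z_*$ on the same line with $|z-z_*|\le1/2$. Since $|v|\le1$ on the disk $D(z_*,8)$, Jensen's formula and the sub-mean value inequality at $z_*$ give
$$\#\{\text{zeros of }v\text{ in }D(z,1)\}\le L,\qquad \iint_{D(z,1)}\big|\log|v|\big|\,dA\le4\pi L.\tag{3}$$
Zeros are counted with multiplicity. The same bounds hold for $w$.

Suppose $z_0\in\Pi_{h_1-10}$, $v(z_0)=0$ and $w(z_0)\ne0$. The points $z_n=G^n(z_0)$, $0\le n\le L$, are zeros of $v$. Since $|w(z_{n+1})-w(z_n)|\le L^{-2}|w(z_n)|$, every ratio $w(z_n)/w(z_0)$ is within $1/2$ of $1$. So these points are distinct and lie in $D(z_0,1)$, contradicting (3). The argument is symmetric, so $v$ and $w$ have the same zeros in $\Pi_{h_1-10}$.

At such a zero, write $v=a\zeta^r+\cdots$ and $w=b\zeta^s+\cdots$, where $\zeta=z-z_0$ and $r,s\le L$. If $r,s\ge2$, the leading terms of (2) give $r=s$. If $r=1<s$, they give $(1+a)^{s-1}=1$, which is impossible because $0<|a|\le L^{-2}$. The case $s=1<r$ is symmetric. Thus $r=s$.

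Hence $u=\log|w/v|$ is harmonic. By (3) and the mean value property, $|u|\le8L$ on $\Pi_{h_1-11}$. The function $u$ is periodic, and in the circle case it is even in $\operatorname{Im}z$. So its horizontal mean is a constant $u_0$, and its Fourier series gives $|u-u_0|\le1/100$ on $\Pi_{h_2}$.

In the germ case $u_0=\log\theta$. In the circle case $F<G<F^3$ on $\mathbb R$, by comparing translation numbers, so $u_0\le\log3.1$. This proves Step 1.

**Step 2: no complete trajectory of $\dot z=iv(z)$ in $\Pi_{h_3}$ meets $\mathbb R$ (circle case) or tends to $i\infty$ (germ case).**

Here *complete* means defined for all real times. Let $\Phi^s$ be the complex flow of $v$. If $z\in\Pi_{h_2}$ and $v(z)\neq0$, the map
$$s\mapsto(\Phi^s(z)-z)/v(z)$$
is $CL^{-2}$-close to the identity in $C^1$ on $|s|<100$. In particular it is injective. By Step 1, there are holomorphic functions $s_F,s_G$ off the zeros of $v$ with
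$$F(z)=\Phi^{s_F(z)}(z),\qquad G(z)=\Phi^{s_G(z)}(z),\qquad |s_F-1|\le CL^{-2},\qquad |s_G|\le5.$$

Suppose a trajectory as in the statement exists. Choose a point $z_0$ on it, real in the circle case. Then $\varphi(t)=\Phi^t(z_0)$ continues to the whole strip $|\operatorname{Re}t|<50$, with values in $\Pi_{h_2}$ and $v\circ\varphi\ne0$. The maps
$$\tilde F(t)=t+s_F(\varphi(t)),\qquad \tilde G(t)=t+s_G(\varphi(t))$$
satisfy $\varphi\tilde F=F\varphi$ and $\varphi\tilde G=G\varphi$. They commute on $|\operatorname{Re}t|<40$, because $\varphi$ is injective on disks of radius $10$.

Apply Corollary 3 to $\tilde F$ with $\Omega=\mathbb C$. In the germ case, $\varphi(t)=\delta t+\mathrm{const}+o(1)$ at $i\infty$, and $\tilde F-T$ decays exponentially there. So we can take $\rho$ integrable at $+\infty$. The resulting chart $\Psi$ extends to $|\operatorname{Re}t|<20$ with bounded derivative.

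The function $\Psi\tilde G-\Psi$ is bounded and $\tilde F$-invariant. It descends to $\mathbb C/\mathbb Z$, so it is constant by Liouville's theorem. Near the base, extend $\Psi\varphi^{-1}$ by the dynamics of $F$. We obtain an element of $\mathcal G$ that conjugates both $F$ and $G$ to translations, contrary to the hypothesis.

**Step 3: every horizontal line in $\Pi_{h_3}$ contains a point where $|v|\le4\delta$.**

Suppose $|v|>4\delta$ on such a line $\mathcal L$. In the circle case, let $\mathcal L_0=\mathbb R$. Then $\mathcal L\ne\mathcal L_0$, and by symmetry we may assume that $\mathcal L$ lies below $\mathcal L_0$. In the germ case, let $\mathcal L_0$ be a horizontal line above $\mathcal L$ such that $|v-\delta|<\delta/10$ on and above $\mathcal L_0$.

The field $-iv$ crosses $\mathcal L_0$ downwards. Every trajectory of $-iv$ starting on $\mathcal L_0$ must reach $\mathcal L$. Otherwise it would stay between the two lines forever. Its backward half is its mirror image in the circle case, and tends to $i\infty$ in the germ case, so Step 2 would be contradicted.

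Following trajectories backwards therefore defines a smooth map from an open subset of $\mathcal L/\mathbb Z$ onto $\mathcal L_0/\mathbb Z$. This map preserves the form $\nu=\operatorname{Re}(dz/v)$, which is closed and vanishes along trajectories. Hence
$$\int_{\mathcal L_0/\mathbb Z}|\nu|\le\int_{\mathcal L/\mathbb Z}|\nu|\le\frac1{4\delta}.$$
In the germ case, the left side is at least $\int_{\mathcal L_0/\mathbb Z} dz/v=1/\delta$. In the circle case, $[0,1]$ contains at least $1/\delta-1$ consecutive intervals $[x,F(x)]$, each contributing at least $1/2$. Both cases give a contradiction.

**Step 4: conclusion, by Carleman's method.**

Choose a smooth convex nondecreasing function $g$ that vanishes on $(-\infty,0]$ and satisfies $t-1\le g(t)\le\max(t,0)$. Then $U=g(\log|v/4\delta|)$ is smooth, periodic and subharmonic, and $0\le U\le L$.

Let $I(y)=\int_0^1U(x+iy)^2dx$. By Step 3, $U$ vanishes somewhere on each horizontal line in $\Pi_{h_3}$, so $I\le\int_0^1U_x^2\,dx$. Therefore
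$$I''=\int_0^1\Delta(U^2)\,dx\ge2\int_0^1U_x^2\,dx\ge I.$$
Since $I\le L^2$, comparison with exponentials gives $I(y)\le2L^2e^{-\operatorname{dist}(iy,\partial\Pi_{h_3})}$. So $I\le1$ on the lines in $\Pi_{h_4}$. The sub-mean value inequality for $U^2$ gives $U\le2$ on $\Pi_{h_4-1}$. There $|v|\le4e^3\delta$. ∎

## 5. Proof of Theorems A(1) and B(1)

### 5.1. Arithmetic

We define bases $\mathcal E_n$ of $\Gamma$. Each consists of a number $\beta_n>0$ and $k$ numbers of modulus less than $\beta_n/2$. Start with $\mathcal E_0=\{1,\alpha_1,\dots,\alpha_k\}$ and $\beta_0=1$.

Let $\beta_{n+1}$ be the largest modulus among the $k$ small elements of $\mathcal E_n$. The basis $\mathcal E_{n+1}$ consists of $\beta_{n+1}$ and the other $k$ elements of $\mathcal E_n$, reduced modulo $\beta_{n+1}$ to their smallest modulus. Put $\delta_n=\beta_{n+1}/\beta_n<1/2$.

**Lemma 5.** $\sum_n\beta_n\ell(\delta_n)\le C\mathcal P(\alpha)$.

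*Proof.* We have $\delta_0=\omega(1)$. The terms with $\delta_n>\beta_n^6$ have bounded sum, and $\mathcal P\ge1$. So consider $n\ge1$ with $\delta_n\le\beta_n^6$.

Passing from $\mathcal E_r$ to $\mathcal E_{r+1}$ multiplies the sum of the moduli of the coordinates of an element by at most $\delta_r^{-1}+3/2\le\delta_r^{-2}$. Thus for $1$ and the $\alpha_j$, this sum in the basis $\mathcal E_n$ is at most $\beta_n^{-2}$. It follows that
$$1=q\beta_n+r_0,\qquad \alpha_j=p_j\beta_n+r_j,\qquad |r_0|,|r_j|\le\delta_n/\beta_n\le1/32,$$
with integers $1\le q\le2/\beta_n$ and $|p_j|\le1/\beta_n$. Hence
$$|q\alpha_j-p_j|=|qr_j-p_jr_0|\le3\delta_n^{2/3}.$$
Choose $s$ with $2/\beta_n\le2^s<4/\beta_n$. Then $\beta_n\ell(\delta_n)\le C2^{-s}\ell(\omega(2^s))$. Different $n$ give different $s$. ∎

### 5.2. Renormalization

**Lemma 6.** Let $F\in\mathcal G$ commute with $T$ and have translation number $\delta\in(0,1/2]$. Suppose $|F-\mathrm{id}|\le K\delta$ on $\Pi_h$, where $h$ exceeds an absolute constant. Let $d(z)$ be the distance from $z$ to $\mathbb C\setminus\Pi_h$.

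Then there is $\Psi\in\mathcal G$ of slope $1$ with $\Psi F=T_\delta\Psi$ and $\Psi(0)=0$. For every $R\ge5$, it is holomorphic on $Q(R,h-C-\log R)$ and satisfies $|\Psi'(z)-1|\le CRe^{-d(z)}$ there.

*Proof.* By (1), $|F-T_\delta|+|F'-1|\le C\delta e^{-d}$ where $d\ge1$. Let $C_1$ be a large absolute constant. Apply Corollary 3 to $F(\delta z)/\delta$ on $\Pi_{(h-C_1)/\delta}$, with $\rho(y)=C\exp(-\max(d(i\delta y),C_1))$. Scaling back and translating gives $\Psi$ on a fundamental strip, with $|\Psi'-1|\le Ce^{-d}$.

A point $z\in Q(R,h-C-\log R)$ reaches that strip in at most $3R/\delta$ iterations of $F^{\pm1}$. Along this orbit, both the change in imaginary part and the logarithm of the derivative are at most $CRe^{-d(z)}\le1$ in modulus. The functional equation gives the result. ∎

**Proposition 7.** There are absolute constants $A,B$ such that an action with $F_1=T$ is linearizable whenever the maps $F_{\alpha_j}$ have height
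$$h\ge A\sum_n\beta_n\ell(\delta_n)+B.$$

*Proof.* Suppose the action is not linearizable. Put $h_0=h$ and $h_{n+1}=(h_n-A\ell(\delta_n))/\delta_n$. The hypothesis gives $h_n-A\ell(\delta_n)\ge B/\beta_n$ for all $n$.

We construct conjugate actions $F^{(n)}$ of $\Gamma/\beta_n$ such that $F^{(n)}_1=T$ and the maps corresponding to $\mathcal E_n/\beta_n$ have height $h_n$.

Given $F^{(n)}$, apply Proposition 4 to $F=F^{(n)}_{\delta_n}$ and the map corresponding to a second small basis element. This element exists because $k\ge2$. The two maps are not simultaneously conjugate to translations, by Lemma 1. We obtain $|F-\mathrm{id}|\le K\delta_n$ on $\Pi_{h'}$, where $h'=h_n-13\ell(\delta_n)-C$.

Let $\Psi_n$ be the chart from Lemma 6. It is $1/10$-close to the identity in $C^1$ on $Q(5,h'-C)$. So for $\gamma\in\mathcal E_n/\beta_n$, the function
$$\Psi_nF^{(n)}_\gamma\Psi_n^{-1}-T_\gamma$$
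is holomorphic and bounded by $1$ on $Q(2,h'-C)$. It is $\delta_n$-periodic, so it extends to $\Pi_{h'-C}$. Conjugate by $z\mapsto z/\delta_n$ to define $F^{(n+1)}$. By (1), the new basis maps have height $(h'-C)/\delta_n$. This is at least $h_{n+1}$ if $A$ is large, which completes the induction.

Now put $\Phi_n(z)=\beta_n\Psi_n(z/\beta_n)$. By Lemma 6, on $Q(10,10)$ we have
$$|\Phi_n'(z)-1|\le C\beta_n^{-1}\exp\big(-\operatorname{dist}(z,\partial\Pi_B)/\beta_n\big).$$
For $B$ large, $\sum_n\sup|\Phi_n-\mathrm{id}|\le1/100$ there. Hence $\Theta_n=\Phi_n\cdots\Phi_0$ converges uniformly on $Q(9,9)$ to a map $\Theta$ with $|\Theta-\mathrm{id}|\le1/100$.

The map $\Theta_n$ conjugates $F_{\beta_{n+1}}$ to $T_{\beta_{n+1}}$. So for $\gamma\in\mathcal E_0$, the function $\Theta_nF_\gamma\Theta_n^{-1}-\mathrm{id}$ has period $\beta_{n+1}$ on $Q(5,5)$. Since $\beta_n\to0$, its limit is constant. Extended by means of $T$, the map $\Theta$ belongs to $\mathcal G$ and linearizes the action. This is a contradiction. ∎

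After a linear change of variable, the lifts of any given germs have height as large as we like. So Lemma 5 and Proposition 7 prove Theorem A(1). They also prove Theorem B(1) for $h\ge C\mathcal P(\alpha)$.

For general $h>0$ in the circle case, choose $n$ with
$$\beta_n\le h/100,\qquad A\sum_{r\ge n}\beta_r\ell(\delta_r)+B\beta_n\le h/4.$$
As $\epsilon\to0$, the maps $F_\gamma$, $\gamma\in\mathcal E_n$, become uniformly close to translations on $\Pi_{h/2}$. Corollary 3, with constant $\rho$, conjugates $F_{\beta_n}$ to $T_{\beta_n}$ by a map arbitrarily close to the identity on $Q(3\beta_n,h/3)$.

For small $\epsilon$, rescaling by $1/\beta_n$ therefore gives an action of $\Gamma/\beta_n$ whose basis maps have height $h/(4\beta_n)$. Proposition 7 applies to it, with initial basis $\mathcal E_n/\beta_n$. This proves Theorem B(1). ∎

## 6. Proof of Theorems A(2) and B(2)

Let $k=2$ and $\mathcal P(\alpha)=\infty$. Fix $h>0$.

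### 6.1. Resonances

Put $\varepsilon(q)=\max_j\operatorname{dist}(q\alpha_j,\mathbb Z)$. Call $q$ a *record* if $\varepsilon(q)<\varepsilon(\tilde q)$ for all $1\le\tilde q<q$.

Each $\omega(2^s)$ equals $\varepsilon(q)$ for a record $q\le2^s$, and a record $q$ contributes at most $2\ell(\varepsilon(q))/q$ to $\mathcal P$. The terms of $\mathcal P$ with $\log\log(1/\omega(2^s))<2^{s/2}$ have finite sum. Hence there are records $q_1<q_2<\cdots$ such that, with $\varepsilon_n=\varepsilon(q_n)$ and $L_n=\log(1/\varepsilon_n)$,
$$\log L_n\ge\sqrt{q_n},\qquad \sum_n\frac{\log L_n}{q_n}=\infty.\tag{4}$$
By discarding initial terms, we take $q_1$ as large as needed in terms of $h$. This is understood in all inequalities below.

Let $p_{n,j}$ be the integer nearest to $q_n\alpha_j$. The vector $w_n=(q_n,p_{n,1},p_{n,2})$ is primitive, because $q_n$ is a record. So $w_n$ and $w_{n+1}$ are not parallel, and for some $j$,
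$$1\le|q_np_{n+1,j}-q_{n+1}p_{n,j}|\le2q_{n+1}\varepsilon_n.$$
Consequently
$$q_{n+1}\ge e^{L_n}/2,\qquad \log L_{n+1}\ge e^{L_n/3}.\tag{5}$$

Identify $\Gamma$ with $\mathbb Z^3$ using the basis $1,\alpha_1,\alpha_2$. Let $\|\gamma\|$ be the sum of the moduli of the coordinates. Put $\pi_n(\gamma)=\langle w_n,\gamma\rangle$ and $\Lambda_n=\ker\pi_n$. Then
$$|\gamma-\pi_n(\gamma)/q_n|\le\|\gamma\|\,\varepsilon_n/q_n.\tag{6}$$
The two numbers $q_n\alpha_j-p_{n,j}$ are independent elements of $\Lambda_n$, of norm at most $2q_n$. Let $\lambda_n$ be the one with $|\lambda_n|=\varepsilon_n$.

Set $w_0=(0,0,1)$, $\Lambda_0=\mathbb Z+\mathbb Z\alpha_1$, and $q_0=a_0=1$. For $n\ge1$, let $a_n$ generate the cyclic group $\Lambda_{n-1}\cap\Lambda_n$. The vector $w_{n-1}\times w_n$ is a nonzero multiple of $a_n$, so $\|a_n\|\le q_n^2$.

Choose $c_n\in\Lambda_{n-1}$ with $\pi_n(c_n)>0$ and $\|c_n\|\le q_{n-1}^2$, as follows. If $a_{n-1}\notin\Lambda_n$, take $c_n=\pm a_{n-1}$. Otherwise take one of the numbers $\pm(q_{n-1}\alpha_j-p_{n-1,j})$. In particular $c_1=1$. Put $b_n=c_n/\pi_n(c_n)$. By (6),
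$$0<c_n\le1,\qquad |b_n-1/q_n|\le\varepsilon_n.$$

Each level $n\geq1$ has one of two types.

- **Type I:** $a_n\notin\Lambda_{n+1}$. Then $c_{n+1}=\pm a_n$.
- **Type II:** $a_n\in\Lambda_{n+1}$.

### 6.2. Inverse renormalization

Put $H_n=L_n^{1/100}$, $\eta_n=\varepsilon_n^{1/2}$ and $\sigma_n=q_n^{-1/2}$. Let $y_1=h$, and define
$$y_{n+1}=y_n-\frac{\log L_n}{100q_n}\ \text{ (germ case)},\qquad y_{n+1}=\max\Big(y_n-\frac{\log L_n}{100q_n},\ \frac{y_n}2\Big)\ \text{ (circle case)}.$$
By (4), $y_n$ decreases to $y_\infty$, where $y_\infty=-\infty$ in the germ case and $y_\infty=0$ in the circle case. We have $|y_n|,|y_{n+1}|\le\log L_n$. In the circle case, $y_{n+1}\ge2^{-n}h\ge10\sum_{r\ge n}\sigma_r$.

Finally, put
$$t_n=y_{n+1}-2b_n,\qquad \zeta_n=-it_n,\qquad \xi_n=\zeta_n+i\sigma_n.$$

Call an action *$n$-admissible* if $F_{c_n}=T_{c_n}$ and the following holds whenever $\|\gamma\|\le q_n^2$:

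- $F_\gamma$ extends holomorphically to $\Pi_{y_n}$, with $|F_\gamma-T_\gamma|\le\eta_n$;
- if moreover $\gamma\in\Lambda_{n-1}$, the same holds on $\Pi_{H_n}$.

The action by translations is $n$-admissible for every $n$.

**Lemma 8.** Let $F$ be an $(n+1)$-admissible action. There is $Y\in\mathcal G$ of slope $1$ such that $\hat F=YFY^{-1}$ is $n$-admissible and:

(a) $Y$ is holomorphic on $Q(1,y_{n+1}-\sigma_n)$, and $|Y-\mathrm{id}|+|Y'-1|\le1/q_n$ there;

(b) $|\hat F_{\lambda_n}(\zeta_n)-\zeta_n|\ge1.8\,\varepsilon_n$ and $|\hat F_{\lambda_n}(\xi_n)-\xi_n|\le1.2\,\varepsilon_n$.

*Proof.* We take a model vector field $X$ and cut the plane along vertical lines. We then reglue using $F$, read in the time coordinate of $X$.

Drop the index $n$ from the parameters, and write $y_+,H_+,\eta_+$, and so on, for those of level $n+1$. Put $m=\pi_n(c)\le q^2$. We repeatedly use
$$q\le(\log L)^2,\qquad L_+\ge\exp(e^{L/3}),\qquad \eta_+=e^{-L_+/2},\qquad q^C\le q_+.$$

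**Step 1: the model.** Let
$$x(z)=e^{2\pi(iz-t)/b},\qquad E(x)=(1+x/D)^D,$$
where $D=\lceil L^{1/4}\rceil$ in type I and $D=\lceil2\exp(L^{1/10})\rceil$ in type II. Define
$$X(z)=E(x(z))\ \text{ (germ case)},\qquad X(z)=\kappa E(x(z))E(x(-z))\ \text{ (circle case)}.$$
Here $\kappa=1+O(e^{-2\pi t/b})$ is chosen so that $1/X$ has mean $1$ on $\mathbb R$.

Let $\varphi$ be the primitive of $1/X$ near the base such that $\varphi-\mathrm{id}$ vanishes at $i\infty$, respectively at $0$. The function $\varphi-\mathrm{id}$ is $b$-periodic. The complex flow $X^s$ satisfies $\varphi X^s=T_s\varphi$. At points of $\Pi_t$ at distance $d$ from $\partial\Pi_t$,
$$|X-1|+|\varphi-\mathrm{id}|\le Ce^{-2\pi d/b}.\tag{7}$$

We have $|x|\le L^{1/10}$ on $\Pi_{y+b}$, and $|x|\le\exp(L^{1/10})$ on $\Pi_{H+1}$. Also $|\log E(x)|\le2|x|$ for $|x|\le D/2$, and always $|E(x)|\le(1+|x|)^D$. Therefore
$$\begin{aligned}
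|X|^{\pm1}&\le e^{\sqrt L}&&\text{on }\Pi_{y+b},\\
|X|&\le e^{\sqrt L}&&\text{on }\Pi_{H+1}\text{ in type I},\\
|X|^{\pm1}&\le\sqrt{H_+}&&\text{on }\Pi_{H+1}\text{ in type II}.
\end{aligned}\tag{8}$$
Note that $e^{\sqrt L}\le\sqrt{H_+}$. It follows that $\varphi$ is holomorphic on $\Pi_{y+b}$ and maps it into $\Pi_{H_+}$. In type II the same is true on $\Pi_{H+1}$.

On the vertical strip $O_j=\{|\operatorname{Re}z-jb|<b/4\}$ we have $\operatorname{Re}x(\pm z)>0$. So $|X|\ge1/2$ there, and $\varphi$ continues along all of $O_j$.

At $z=jb-is$, with $s$ real, $X$ is positive and $E(x(z))\ge1+e^{2\pi(s-t)/b}$. Integrating $1/X$ shows that $\varphi$ maps the middle line of $O_j$ into $\Pi_{t+b}$. In the circle case this uses symmetry and the fact that $t|\kappa-1|$ is much smaller than $b$. Since $y_+=t+2b$, we get
$$\varphi(O_j)\subset\Pi_{y_+}.\tag{9}$$

**Step 2: representatives of $\Gamma/\Lambda_n$.** Write $\pi_n(\Lambda_{n-1})=m_0\mathbb Z$ with $m_0>0$. Then $m_0$ divides $m$. The group $\Lambda_{n-1}$ is generated by the cross products of $w_{n-1}$ with the coordinate vectors. So Bézout's identity gives $u_0\in\Gamma$ and $u_1\in\Lambda_{n-1}$, of norm at most $q^C$, with $\pi_n(u_0)=1$ and $\pi_n(u_1)=m_0$.

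Write each $j\in\mathbb Z$ as $j_0+j_1m_0+j_2m$, with $0\le j_0<m_0$ and $0\le j_1<m/m_0$. Put
$$\gamma_j=j_0u_0+j_1u_1+j_2c.$$
Then $\pi_n(\gamma_j)=j$ and $\gamma_{j+m}=\gamma_j+c$. For $\|\gamma\|\le q^2$, the element
$$\lambda(\gamma,j)=\gamma+\gamma_j-\gamma_{j+\pi_n(\gamma)}$$
lies in $\Lambda_n$ and has norm at most $q^C$. If $\gamma\in\Lambda_{n-1}$, it lies in $\Lambda_{n-1}\cap\Lambda_n=\mathbb Za_n$.

**Step 3: gluing.** Put $A_j=F_{\gamma_j}T_{-\gamma_j}$ and $\tau_j=\varphi^{-1}A_{j-1}^{-1}A_j\varphi$. Near the base,
$$\tau_j(z)=X^{s_j(\varphi(z))}(z),\qquad s_j(u)=(F_\mu-T_\mu)(u-\gamma_j),\qquad \mu=\gamma_j-\gamma_{j-1}.$$
Since $\|\mu\|\le q^C$, admissibility gives $|s_j|\le\eta_+$ on $\Pi_{y_+}$. In the germ case, $s_j$ has period $c_+\le1$ and vanishes at $i\infty$. So the Schwarz lemma gives $|s_j(u)|\le\eta_+e^{-\operatorname{Im}u-y_+}$ in that case.

By (7), (8) and (9), the formula above extends $\tau_j$ to $O_j\cap\Pi_{H+1/2}$, with
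$$|\tau_j(z)-z|\le\eta_+^{2/3}e^{-|\operatorname{Im}z|},\qquad \tau_{j+m}=T_c\tau_jT_{-c}.$$
Apply Lemma 2 after rescaling by $1/b$. The Lipschitz condition holds because $mb=c\le1$. Scaling back, we obtain maps $\psi_j$ with
$$\psi_j=\psi_{j-1}\tau_j,\qquad \psi_{j+m}=T_c\psi_jT_{-c},\qquad |\psi_j-\mathrm{id}|\le\eta_+^{1/2}.$$
The inverse $\psi_j^{-1}$ is holomorphic on
$$V_j^*=\{z\in\Pi_H:(j-0.1)b<\operatorname{Re}z<(j+1.1)b\}.$$

Near the base in $V_j^*$, define $J=A_j\varphi\psi_j^{-1}$. These definitions agree on overlaps, and $JT_c=F_cJ$.

The map $J$ belongs to $\mathcal G$ and has slope $1$. In the germ case, this is because each $\psi_j-\mathrm{id}$ has a limit at $i\infty$. In the circle case, $J'>0$ on $\mathbb R$, and $JT_c=F_cJ$ gives $J(x)/x\to1$.

Let $Y=J^{-1}$ and $\hat F=YFY^{-1}$. Then $\hat F_c=T_c$.

**Step 4: admissibility.** Let $\|\gamma\|\le q^2$. Put $j'=j+\pi_n(\gamma)$ and $\lambda=\lambda(\gamma,j)$. Since $A_{j'}^{-1}F_\gamma A_j=T_{\gamma_{j'}}F_\lambda T_{-\gamma_j}$, near the base in $V_j^*$ we have
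$$\hat F_\gamma=\psi_{j'}\,T_{\pi_n(\gamma)b}\,R\,\psi_j^{-1},\qquad R(z)=X^{S(\varphi(z))}(z),\tag{10}$$
where
$$S(u)=\gamma-\pi_n(\gamma)b+(F_\lambda-T_\lambda)(u-\gamma_j).$$
By (6), $|\gamma-\pi_n(\gamma)b|\le q^C\varepsilon$. Since $\lambda\in\Lambda_n$, the last term of $S$ is holomorphic and bounded by $\eta_+$ on $\Pi_{H_+}$.

Let $r$ be $y$ or $H$. Suppose $R$ extends to $\Pi_{r+b/2}$ with $|R-\mathrm{id}|\le\varepsilon^{2/3}$, for every $j$. Then (10) extends $\hat F_\gamma$ to each $V_j^*\cap\Pi_r$. Consecutive extensions agree near the base, hence on their connected overlap. So $\hat F_\gamma$ extends to $\Pi_r$, with $|\hat F_\gamma-T_\gamma|\le\eta$.

We verify this condition on $R$ in the three required cases.

- **$r=y$.** The function $S\circ\varphi$ is holomorphic and bounded by $q^C\varepsilon$ on $\Pi_{y+b}$. By (8), $R$ moves points by at most $q^C\varepsilon e^{\sqrt L}\le\varepsilon^{2/3}$.
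- **$r=H$, $\gamma\in\Lambda_{n-1}$, type I.** Here $\lambda\in\mathbb Za_n=\mathbb Zc_+$, so $F_\lambda=T_\lambda$ and $S$ is constant. Thus $R$ is a flow map of $X$, and it extends across the zeros of $X$. By (8), the same bound holds.
- **$r=H$, $\gamma\in\Lambda_{n-1}$, type II.** The element $m\gamma-\pi_n(\gamma)c$ lies in $\mathbb Za_n\subset\Lambda_{n+1}$ and has norm at most $q^C$. By (6) at level $n+1$, $|\gamma-\pi_n(\gamma)b|\le\varepsilon_+$. So $S\circ\varphi$ is holomorphic and bounded by $2\eta_+$ on $\Pi_{H+1}$. By (8), $R$ moves points by at most $2\eta_+\sqrt{H_+}\le\varepsilon^{2/3}$.

Hence $\hat F$ is $n$-admissible.

**Step 5: properties (a) and (b).** For $|j|\le3q$ we have $\|\gamma_j\|\le q^C$, so $|A_j-\mathrm{id}|\le\eta_+$ on $\Pi_{y_+}$. By (7), $J$ is holomorphic on $Q(2,y_+-\sigma/2)$, with $|J-\mathrm{id}|\le e^{-\sqrt q}$. Cauchy's inequality and Rouché's theorem give (a).

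For $\gamma=\lambda_n$ we have $j'=j$ and $S=\lambda_n+O(\eta_+)$. On $\Pi_{t+b}$ we have $|X|\le C$ and $|X'|\le Cq$. So (10) gives
$$\hat F_{\lambda_n}(z)-z=\lambda_nX(z)+O(q\varepsilon^2)\qquad\text{for }z=\zeta_n,\xi_n.$$
Since $x(\zeta_n)=1$ and $E(1)\ge2$, we have $X(\zeta_n)\ge1.9$. By (7), $|X(\xi_n)|\le1.1$. This proves (b). ∎

### 6.3. The limit action

For each $N$, start with the action by translations at level $N+1$, and apply Lemma 8 repeatedly. For $n=N,\dots,1$, this gives $n$-admissible actions $F^{n,N}$ and conjugacies $Y_{n,N}$.

The numbers $y_{n+1}-2\sum_{r\ge n}\sigma_r$ exceed $y_\infty$ and tend to $y_\infty$. So infinitely many of them are smaller than all their predecessors. Let $\mathcal N$ be the set of these indices $n\ge2$. For $n\in\mathcal N$,
$$y_{n+1}<y_{j+1}-2\sigma_j\qquad\text{for all }j<n.$$
Also $\sum_{r>j}1/q_r\le\sigma_j$. So by (a), for $n\in\mathcal N$ and $N\ge n$, the composition $Z_{n,N}=Y_{1,N}\cdots Y_{n-1,N}$ is holomorphic on $W_n=Q(1/2,y_{n+1})$, and
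$$|Z_{n,N}-\mathrm{id}|+|Z_{n,N}'-1|\le1/100.\tag{11}$$

By Montel's theorem and a diagonal argument, we can let $N\to\infty$ along a subsequence so that:

- the maps $F^{1,N}_{\pm\alpha_j}$ converge on $\Pi_h$;
- for every $n\in\mathcal N$, $Z_{n,N}\to Z_n$ and $F^{n,N}_{\lambda_n}\to G_n$ on $W_n$.

Each fixed word in the generators converges near the base. So the limits define an action $F$ with $F_1=T$ and $|F_{\alpha_j}-T_{\alpha_j}|\le\eta_1$ on $\Pi_h$. The estimates (b) and (11) pass to the limit.

The map $G_n$ moves points by at most $2\eta_n$, so it sends $W_n^*=Q(1/4,t_n+b_n)$ into $W_n$. Near the base in $W_n^*$, we have $F_{\lambda_n}Z_n=Z_nG_n$.

Suppose $F$ is linearized by $\Theta\in\mathcal G$, normalized to have slope $1$. Then $\Theta$ commutes with $T$. So for some $y_*>y_\infty$, it is holomorphic on $\Pi_{y_*}$, with $\log\Theta'$ uniformly continuous there.

For large $n\in\mathcal N$ we have $Z_n(W_n)\subset\Pi_{y_*}$. This follows from (11), together with real symmetry in the circle case. By analytic continuation, $\Xi=\Theta Z_n$ satisfies
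$$\Xi(G_n(z))-\Xi(z)=\lambda_n\qquad\text{on }W_n^*.$$
For large $n$, the ratio $\Xi'/\Xi'(\zeta_n)$ is within $1/10$ of $1$ on the convex set $W_n\cap D(\zeta_n,2\sigma_n)$. This set contains $\zeta_n$, $\xi_n$ and their images under $G_n$. Hence
$$|G_n(\zeta_n)-\zeta_n|\le\tfrac{11}{9}\,|G_n(\xi_n)-\xi_n|,$$
which contradicts (b).

Thus $F_{\alpha_1}$ and $F_{\alpha_2}$ descend to commuting germs, or circle diffeomorphisms, with rotation numbers $\alpha_1$ and $\alpha_2$. By Lemma 1, neither is linearizable. Finally, $\eta_1$ is arbitrarily small when $q_1$ is large. This proves Theorems A(2) and B(2). ∎

## 7. Centralizers and Siegel disks

*Proof of Corollary C.* Here $q_n$ denotes the continued fraction denominators of $\alpha$.

Suppose the series converges, and let $g$ be an invertible germ commuting with a non-linearizable germ $f$ of rotation number $\alpha$. Then $|g'(0)|=1$, since otherwise the Koenigs coordinate of $g$ would linearize $f$. Write $g'(0)=e^{2\pi i\alpha'}$.

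If $\alpha'\notin\mathbb Q+\mathbb Q\alpha$, then $\mathcal P(\alpha,\alpha')\le\mathcal P(\alpha)<\infty$, contradicting Theorem A(1). Since $f$ is formally linearizable, $g$ is determined by its multiplier. So the centralizer is countable.

Now suppose the series diverges. It still diverges over the indices $n$ with $q_{n+1}\ge16q_n^2$. For these indices, consider the intervals
$$[\,p/q_n,\ p/q_n+4/q_{n+1}\,],\qquad p\in\mathbb Z.$$
Each contains at least two disjoint intervals belonging to the next such index. Nested intersections therefore give uncountably many numbers $\alpha'$, and we choose one outside $\mathbb Q+\mathbb Q\alpha$.

The pair $(\alpha,\alpha')$ satisfies $\omega(q_n)\le q_{n+1}^{-1/2}$ for all these indices. Hence $\mathcal P(\alpha,\alpha')=\infty$, and Theorem A(2) applies. ∎

**Remark.** Apply the last construction to a number $\alpha$ with $\log q_{n+1}\sim q_n^2$. It gives a pair $(\alpha_1,\alpha_2)$ with $\mathcal P<\infty$ and $\liminf\omega(m)^{1/m}=0$, and so $\mathcal B=\infty$. All commuting germs with these rotation numbers are linearizable, but their Siegel disks have no uniform size.

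To see this, let $\varepsilon=\max_j|q\alpha_j-p_j|$ be small, and let $c>0$ be a small absolute constant. Compose the rotation by $p_j/q$ with the time-$(\alpha_j-p_j/q)$ map of the vector field $2\pi iz(1+cz^q/\varepsilon)\,\partial_z$. The resulting maps commute and are univalent on the unit disk. They have a periodic orbit of modulus $(\varepsilon/c)^{1/q}$, which can be arbitrarily small. In particular, the hypothesis of non-linearizability in Proposition 4 cannot be dropped.
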